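\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vv}{\mathsf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\dist}{\operatorname{dist}}

\title{Non-convex gradient models outside the free field\\
universality class in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study gradient interface models whose even nearest neighbor potentials, one for each lattice direction, differ from $s^2/2$ by a Schwartz function. In every dimension $d\ge2$ we construct such a model in which no tempered ergodic gradient Gibbs measure of zero tilt scales to a Gaussian free field, along any sequence of scales. The surface tension is nevertheless strictly convex at zero. The covariances of a bounded local observable are not summable over a plane, so for $d\ge3$ they do not decay like $|x|^{-d}$. The proof uses a multi-scale estimate for planar Coulomb gases which is uniform in the number of components of the charges.
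\end{abstract}

\section{Introduction}

A gradient model describes an interface in $\RR^{d+1}$ by heights $\phi(x)\in\RR$, $x\in\ZZ^d$, with the formal Hamiltonian
\begin{equation}\label{ham}
H(\phi)=\sum_x\sum_{i=1}^dV^i\big(\phi(x+e_i)-\phi(x)\big).
\end{equation}
For quadratic potentials the field is Gaussian. The central question is how much of this Gaussian behavior survives on large scales for other potentials.

For uniformly convex potentials all of it does. The surface tension is strictly convex, and each tilt carries one ergodic gradient Gibbs measure \cite{FS}. This measure scales to a Gaussian free field \cite{NS,GOS}, and its covariances decay like $|x|^{-d}$ \cite{DD}.

Cotar, Deuschel and M\"uller \cite{CDM} proved strict convexity of the surface tension at high temperature for non-convex perturbations $V^i=V_0^i+g_0^i$ with $(g_0^i)''\in L^1(\RR)$. Uniqueness, the $|x|^{-d}$ decay and the free field limit were then obtained in a similar regime \cite{CD}. At low temperature and small tilt, renormalization gives strict convexity and the free field limit \cite{AKM,Hi,AK}. At intermediate temperatures uniqueness can fail \cite{BK}. Even then, every ergodic state of zero tilt scales to a free field if $e^{-V}$ is a mixture of centered Gaussians \cite{BS}. Buchholz, Cotar and Schweiger \cite{BCS} recently extended this to even potentials with bounded second derivative and $V'(s)\ge\alpha s$ for $s\ge0$. They also record the general conjecture that the scaling limit is a free field whatever the potential.

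We show that this universality fails for the class of Hamiltonians of \cite{CDM}. It fails in every dimension, including $d=3$, and already for even potentials at zero tilt. A free field has spectral density $1/(k,\mathsf Ak)$ for some matrix $\mathsf A$. In our examples the spectral density at small $k$ is, up to a prescribed relative error, the reciprocal of
\begin{equation}\label{cont}
D^0_\gamma(k)=|k|^2+\gamma\,\frac{k_1^2k_2^2}{k_1^2+k_2^2},
\end{equation}
where $\gamma>0$ is arbitrary. This is not a quadratic form.

The mechanism is as follows. A rapidly oscillating potential is sensitive to $\theta=\Omega\nu\phi$ modulo $\Lambda$, where $\Lambda\subset\RR^N$ is a lattice, $\nu$ is a unit vector and $\Omega$ is large. The field $\theta$ behaves like an additional spin with values in a torus. We let only $V^1$ and $V^2$ oscillate, so each plane parallel to $e_1,e_2$ carries its own spin system. If these spin systems stay massless and do not lock to $\phi$ or to each other, then integrating them out produces the second term in \eqref{cont}.

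Two kinds of excitation can prevent this. Vortices have charges in $\Lambda$, and the terms that cause locking have charges in the dual lattice $\Lambda^*$. For $N=1$ one cannot make both kinds of charge large. For large $N$ one can.

This last idea comes from physics. Plamadeala, Mulligan and Nayak \cite{PMN} used high-dimensional lattices to predict critical phases without relevant perturbations, and stacks of critical layers are the sliding phases of O'Hern, Lubensky and Toner \cite{OLT}. To make it rigorous we need a form of the Fr\"ohlich--Spencer theorem on the planar Coulomb gas \cite{FrS,KP} with constants independent of $N$. We prove one from Ginibre's inequality \cite{Gi}. The test functions in that proof are modeled on the spin waves of \cite{FrS}, and the decomposition into islands follows \cite{Ga,DRS}.

\section{Main results and outline of the proof}

Let $T=(\ZZ/M\ZZ)^d$ with $M\ge3$, and let $X=\{\phi:T\to\RR:\ \phi(0)=0\}$. For an edge $e=(x,i)$ put $\nabla\phi(e)=\phi(x+e_i)-\phi(x)$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $\ell^2$ product and norm, and $\nabla^*$ for the adjoint of $\nabla$. The inverse temperature is $\beta=1$. The free energy at tilt $u\in\RR^d$ is
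\[
f_M(u)=-\log\int_X\exp\Big(-\sum_{e=(x,i)}V^i(\nabla\phi(e)+u_i)\Big)\,d\phi ,
\]
and $\la\cdot\ra$ denotes the corresponding Gibbs expectation at $u=0$.

Set $\lambda_i(k)=4\sin^2(k_i/2)$ and
\[
D_\gamma(k)=\sum_{i=1}^d\lambda_i(k)+\gamma\,\frac{\lambda_1(k)\lambda_2(k)}{\lambda_1(k)+\lambda_2(k)},
\]
where the fraction is $0$ if $\lambda_1=\lambda_2=0$. We also write $D_\gamma$ for the associated Fourier multiplier. For a real function $a$ on the edges let
\[
S_M(a)=(\nabla^*a,D_\gamma^{-1}\nabla^*a).
\]

\begin{thm}\label{main}
Let $d\ge2$, $\gamma>0$ and $0<\eps\le\frac12$. There are even, real analytic Schwartz functions $g^1,g^2$ such that the potentials
\begin{equation}\label{pot}
V^i(s)=\tfrac12s^2+g^i(s)\quad(i=1,2),\qquad V^i(s)=\tfrac12s^2\quad(i\ge3)
\end{equation}
satisfy, for all $M$, $a$ and $u$,
\begin{equation}\label{cov}
\big|\la(a,\nabla\phi)^2\ra-S_M(a)\big|\le\eps\|a\|^2,
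\end{equation}
\begin{equation}\label{dom}
\la e^{(a,\nabla\phi)}\ra\le e^{\|a\|^2/2},\qquad f_M(u)\ge f_M(0)+\tfrac12|T|\,|u|^2 .
\end{equation}
\end{thm}

A gradient Gibbs measure is a law $\mu$ of a field $\eta=\nabla\phi$ on the edges of $\ZZ^d$ which satisfies the DLR equations for \eqref{ham}; see \cite{FS,Sh}. It is tempered if $\mu(\eta(e)^2)<\infty$, and it has zero tilt if $\mu(\eta(e))=0$, for all $e$. For finitely supported $a$ and for $f\in C_c^\infty(\RR^d,\RR^d)$ put
\[
S(a)=\int_{[-\pi,\pi]^d}\frac{|\widehat{\nabla^*a}(k)|^2}{D_\gamma(k)}\frac{dk}{(2\pi)^d},\qquad
Y_R(f)=R^{-d/2}\sum_{x,i}f_i(x/R)\,\eta(x,i).
\]
We say that $\mu$ scales to a Gaussian free field along $R_n\to\infty$ if there is a positive definite matrix $\mathsf A$ such that, for every $f$, the variable $Y_{R_n}(f)$ converges in law to a centered Gaussian of variance
\[
\int_{\RR^d}\frac{|k\cdot\hat f(k)|^2}{(k,\mathsf Ak)}\frac{dk}{(2\pi)^d}.
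\]

\begin{thm}\label{inf}
Let $2\eps<\gamma/(4+\gamma)$, and take the potentials constructed for Theorem~\ref{main}. Tempered ergodic gradient Gibbs measures of zero tilt exist, and every such measure $\mu$ has the following properties.
\begin{enumerate}
\item[(a)] $|\mu((a,\eta)^2)-S(a)|\le\eps\|a\|^2$ for all finitely supported $a$.
\item[(b)] There is no sequence of scales along which $\mu$ scales to a Gaussian free field.
\item[(c)] For a smooth bounded function $w$ with bounded derivative, which does not depend on $\mu$,
\[
\sum_{x\in\ZZ^2\times\{0\}}\big|\cov_\mu\big(w(\eta(0,1)),\,w(\eta(x,1))\big)\big|=\infty .
\]
\end{enumerate}
\end{thm}

\begin{rem}
The potentials \eqref{pot} have the form treated in \cite{CDM}: take $(V_0^i)''=\max((V^i)'',\frac12)$, so that $(g_0^i)''$ is nonpositive, bounded and compactly supported. Hence the surface tension of the same Hamiltonian is uniformly convex at high temperature. At $\beta=1$ it still grows quadratically away from $u=0$, by \eqref{dom}. So (b) is not caused by a degenerate surface tension. Nor is it caused by mixing several phases, since $\mu$ is ergodic.
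\end{rem}

\begin{rem}
Two limitations should be noted. First, the potentials depend on the direction, as they may in \cite{CDM}, and the construction uses this. We make no claim about $V^1=\dots=V^d$. Second, we show that the fields $Y_R$ are tight and we determine the covariance of every limit point up to the error $\eps$. We do not prove that the limit point is unique, or that it is Gaussian.
\end{rem}

\subsection*{Outline of the proof of Theorem~\ref{main}}

\subsubsection*{Step 1: The potentials}

Put $t=\sqrt\gamma/2$ and $\delta=\eps/4$. We will choose, in this order, a lattice $\Lambda\subset\RR^N$, a unit vector $\nu\in\RR^N$ and large numbers $\Omega$ and $A$. With $\omega_1=\Omega+t$ and $\omega_2=\Omega-t$ define
\begin{equation}\label{g}
\Theta(y)=\sum_{n\in\Lambda}e^{-|y-n|^2/2},\qquad
g^i(s)=-\log\Big(1+Ae^{-\delta s^2/2}\,\Theta(\omega_is\nu)\Big).
\end{equation}
The function $\Theta$ is positive, even, periodic and real analytic. Hence $g^i$ is an even, real analytic Schwartz function.

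\subsubsection*{Step 2: Lifting to a Gaussian weight on a group}

Let $U$ be the Voronoi cell of $\Lambda$. Let $\chi$ be the convolution of $1_U$ with the centered Gaussian density of covariance $(1-\delta/2)^{-1}\mathrm{Id}$. Then $\chi$ is even and $\sum_{n\in\Lambda}\chi(y-n)=1$. For $i=1,2$ we therefore have
\begin{equation}\label{lift}
e^{-V^i(s)}=\sum_{n\in\Lambda}\mathcal M(s,\omega_is\nu-n),\qquad
\mathcal M(s,y)=Ae^{-(1+\delta)s^2/2-|y|^2/2}+e^{-s^2/2}\chi(y).
\end{equation}

Call the edges $(x,1)$ and $(x,2)$ \emph{horizontal}, and let $E_h$ be the set of these edges. A \emph{layer} is a copy of $\TT=(\ZZ/M\ZZ)^2$ obtained by fixing $x_3,\dots,x_d$. We write $\nabla_h$ for the gradient on horizontal edges. We write $G$ for the inverse of $-\Delta$ on functions on $\TT$ with sum zero, and apply it layer by layer and component by component. Let
\[
W=X\times(\RR^N)^{E_h},\qquad\Gamma=X\times\Lambda^{E_h}.
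\]
For $(\phi,n)\in W$ and $e=(x,i)\in E_h$ put
\[
y_e=\omega_i\nabla\phi(e)\,\nu-n_e,\qquad Q(\phi,n)=\|\nabla\phi\|^2+\|y\|^2 .
\]
By \eqref{lift}, the Gibbs measure is the $\phi$-marginal of the probability measure on $\Gamma$ with density proportional to
\begin{equation}\label{joint}
\prod_{e\in E_h}\mathcal M(\nabla\phi(e),y_e)\prod_{e\notin E_h}e^{-\nabla\phi(e)^2/2}.
\end{equation}
We keep the notation $\la\cdot\ra$ for this measure. Its second moments will be compared with those of the weights $e^{-\kappa Q/2}$ on $\Gamma$, for $\kappa$ close to $1$.

\subsubsection*{Step 3: The Gaussian reference model}

Let $W_0\subset W$ be the subspace on which $n=\nabla_hh$ for some $h:T\to\RR^N$. Here $h$ is determined up to a constant on each layer. Let $J$ be the Fourier multiplier $t(\lambda_1-\lambda_2)/(\lambda_1+\lambda_2)$, set to $0$ where $\lambda_1=\lambda_2=0$. Note that $|J|\le t$. Change variables by
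\begin{equation}\label{theta}
h=\nu\,(\Omega+J)\phi-\theta .
\end{equation}
Then $y_e=\nu\big(\pm t\nabla\phi(e)-\nabla J\phi(e)\big)+\nabla\theta(e)$, with the sign $+$ for $i=1$ and $-$ for $i=2$. In Fourier space the cross term in $\|y\|^2$ vanishes, because $\lambda_1(t-J)=\lambda_2(t+J)$. Moreover
\[
\lambda_1(t-J)^2+\lambda_2(t+J)^2=\gamma\lambda_1\lambda_2/(\lambda_1+\lambda_2).
\]
Hence
\begin{equation}\label{diag}
Q=(\phi,D_\gamma\phi)+\|\nabla_h\theta\|^2\qquad\text{on }W_0 .
\end{equation}
Under $e^{-Q/2}$ on $W_0$, the field $\phi$ thus has covariance $D_\gamma^{-1}$, and $\theta$ is an independent planar free field on each layer.

It remains to compare $\Gamma$ with $W_0$. Enlarging $\Gamma$ gives an upper bound, whose error comes from a Coulomb gas with charges in $\Lambda$. Shrinking $\Gamma$ gives a lower bound, whose error comes from a Coulomb gas with charges in $2\pi\Lambda^*$. Lemma~\ref{gas} controls both errors.

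\section{Consequences of Ginibre's inequality}

In this section $W$ is any finite-dimensional real vector space, $Q$ is a positive definite quadratic form on $W$, and $\ell$ is a fixed linear functional. For a closed subgroup $\Gamma\subset W$, let $\vv(\Gamma,Q)$ be the mean of $\ell^2$ under the probability measure with density proportional to $e^{-Q/2}$ with respect to Haar measure on $\Gamma$. If $\Gamma$ is a subspace, then $\vv(\Gamma,Q)=\sup_{\Gamma\setminus0}\ell^2/Q$.

The first lemma is a version of Ginibre's inequality \cite{Gi}. For closely related statements on lattice Gaussians see \cite{FP,RS}.

\begin{lemma}\label{gin}
Let $a\in W$ and $c_0\in\RR$. Let $P\ge0$ be a nonzero continuous positive definite function on $\Gamma$. Suppose that $x\in\Gamma+a$ has density proportional to $e^{-Q/2}$, and that $x'\in\Gamma$ has density proportional to $e^{-Q/2}P$. Then
\[
\EE(\ell(x)-c_0)^2\ge\EE\,\ell(x')^2 .
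\]
In particular, $\vv(\Gamma,Q)$ decreases in $Q$ and increases in $\Gamma$.
\end{lemma}

\begin{proof}
Take $x,x'$ independent and put $u=x+x'$, $v=x-x'$. The pair $(u,v)$ ranges over $\bigcup_C C\times C$, where $C$ runs through the finitely many cosets of $2\Gamma$ in $\Gamma+a$. The change of variables preserves Haar measure up to a constant. We have $Q(x)+Q(x')=\frac12(Q(u)+Q(v))$ and
\[
(\ell(x)-c_0)^2-\ell(x')^2=(\ell(u)-c_0)(\ell(v)-c_0).
\]
Put $F=(\ell-c_0)e^{-Q/4}$. The difference of the two expectations is a positive multiple of
\[
\sum_C\iint_{C\times C}F(u)F(v)\,P\Big(\frac{u-v}2\Big)\,du\,dv\ \ge0 .
\]
For monotonicity in $Q$ take $P=e^{-(Q'-Q)/2}$ with $Q'\ge Q$. For monotonicity in $\Gamma$, condition on the coset of the smaller group.
\end{proof}

We need two consequences of Poisson summation. First, if a quadratic form $Q'\ge0$ is positive definite on the span of $\Gamma$, then
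\begin{equation}\label{shift}
\int_{\Gamma+a}e^{-Q'/2}\le\int_\Gamma e^{-Q'/2}.
\end{equation}
Indeed, for positive definite $Q'$ the left side has a nonnegative Fourier transform in $a$, and the general case follows by a monotone limit.

Second, suppose that $\Gamma$ spans $W$. Let $\mathcal C$ be the covariance form of the Gaussian $e^{-Q/2}$ on $W$. Let $m$ be distributed on the discrete group $\{m\in W^*:m(\Gamma)\subset2\pi\ZZ\}$ with weight $e^{-\mathcal C(m,m)/2}$. Then the Laplace transform of $\ell$ on $\Gamma$ is $e^{s^2\mathcal C(\ell,\ell)/2}\,\EE e^{is\mathcal C(\ell,m)}$, and so
\begin{equation}\label{dual}
\vv(\Gamma,Q)=\vv(W,Q)-\EE\,\mathcal C(\ell,m)^2 .
\end{equation}

The next lemma allows us to set a costly charge to zero, except on an event of small probability.

\begin{lemma}\label{release}
Let $L\subset\RR^N$ be a lattice and let $\varpi:W\to\RR^N$ be linear with $\varpi(\Gamma)\subset L$. Let $c\ge0$ be a quadratic form on $\RR^N$ with $c\circ\varpi\le Q$. Put
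\[
\Gamma^0=\Gamma\cap\ker\varpi,\qquad \tilde Q=Q-\tfrac12c\circ\varpi,\qquad z=\sum_{v\in L\setminus0}e^{-c(v)/4}.
\]
Then
\[
\vv(\Gamma,Q)-\vv(\Gamma^0,Q)\le z(1+z)\big[\vv(\Gamma,\tilde Q)-\vv(\Gamma^0,Q)\big].
\]
\end{lemma}

\begin{proof}
For $v\in\varpi(\Gamma)$ let $Z_v$ be the integral of $e^{-(Q-c\circ\varpi)/2}$ over the coset $\{\varpi=v\}$ in $\Gamma$. Let $m_v$ be the conditional mean of $\ell^2$ on this coset; it is the same for $Q$ and $\tilde Q$. By \eqref{shift} we have $Z_v\le Z_0$. By Lemma~\ref{gin} we have $m_v\ge m_0=\vv(\Gamma^0,Q)$.

The coset has weight $Z_ve^{-c(v)/2}$ under $Q$ and weight $Z_ve^{-c(v)/4}$ under $\tilde Q$. The first total weight is at least $Z_0$, and the second is at most $(1+z)Z_0$. So for $v\ne0$ the ratio of the two probabilities is at most $(1+z)e^{-c(v)/4}\le z(1+z)$. Multiply by $m_v-m_0\ge0$ and sum over $v$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

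The main estimate is the following lemma. Its proof is given at the end of this section.

\begin{lemma}\label{gas}
There is an absolute constant $K\ge32$ with the following property. Let $N\ge1$, let $L\subset\RR^N$ be a lattice, let $c\ge0$ be a quadratic form on $\RR^N$, and let $r\ge K$. Assume that
\begin{equation}\label{hyp}
\sum_{v\in L\setminus0}e^{-c(v)/4}\le r^{-9},\qquad
\sum_{v\in L\setminus0}r^{-|v|^2/K}\le r^{-16}.
\end{equation}
Let $q\in L^{\TT}$, $\sum_xq_x=0$, be random with weight $\exp\big(-\frac12(q,Gq)-\frac12\sum_xc(q_x)\big)$. Then for every $M$ and every $\sigma:\TT\to\RR^N$,
\[
\EE(q,\sigma)^2\le r^{-3}\|\nabla\sigma\|^2 .
\]
\end{lemma}

Write $\Lambda^*=\{p:p\cdot\Lambda\subset\ZZ\}$.

\begin{lemma}\label{siegel}
For every $R\ge1$ there are $N\ge2$ and a lattice $\Lambda\subset\RR^N$ such that $\sum_{n\in\Lambda\setminus0}e^{-|n|^2/R}\le1/R$ and $|p|\ge R$ for all $p\in\Lambda^*\setminus0$.
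\end{lemma}

\begin{proof}
Let $L$ be a Haar-random lattice of covolume one in $\RR^N$. Siegel's theorem \cite{Si} states that $\EE\sum_{v\in L\setminus0}F(v)=\int F$ for Riemann integrable $F\ge0$ of compact support, hence by monotone convergence also for Gaussians. The dual $L^*$ has the same law as $L$.

Put $\Lambda=\sqrt{4\pi R}\,L$. The sum in the statement has mean $2^{-N}$. The mean number of $p\in\Lambda^*\setminus0$ with $|p|\le R$ is the volume of the ball of radius $R\sqrt{4\pi R}$ in $\RR^N$. Both means tend to $0$ as $N\to\infty$.
\end{proof}

Fix $r\ge K$ with $2(1+t^2)r^{-3}\le\delta$. By Lemma~\ref{siegel} we can fix $\Lambda$ with
\begin{equation}\label{Lam}
\sum_{n\in\Lambda\setminus0}\exp\Big(-\frac{|n|^2}{4K(1+t^2)}\Big)\le r^{-16},\qquad|p|\ge K\quad(p\in\Lambda^*\setminus0).
\end{equation}
Next fix a unit vector $\nu$ such that, for some $c_\nu>0$,
\begin{equation}\label{dio}
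|\nu\cdot p|\ge c_\nu|p|^{-N}\qquad(p\in\Lambda^*\setminus0).
\end{equation}
Almost every $\nu$ has this property, by Borel--Cantelli and the convergence of $\sum_{p\ne0}|p|^{-N-1}$.

We return to $W,\Gamma,Q,W_0$ from Section~2. Call a functional
\[
\ell=(a,\nabla\phi)+(b,y)
\]
\emph{admissible} if $b:E_h\to\RR^N$ has sum zero over the edges of each direction in each layer. Put $\|\ell\|^2=\|a\|^2+\|b\|^2$, so that $\ell^2\le\|\ell\|^2Q$.

\begin{prop}\label{theta-model}
If $\Omega$ is large enough, then for all $M$, all $\kappa\in[\frac12,2]$ and all admissible $\ell$,
\[
|\kappa\,\vv(\Gamma,\kappa Q)-\vv(W_0,Q)|\le\delta\|\ell\|^2 .
\]
\end{prop}

\begin{proof}
Multiplying $(\phi,n)$ by $\sqrt\kappa$ shows that $\kappa\,\vv(\Gamma,\kappa Q)=\vv(\Gamma_\kappa,Q)$, where $\Gamma_\kappa$ is defined with $\Lambda_\kappa=\sqrt\kappa\Lambda$ in place of $\Lambda$. We will use twice that $(q,Gq)\ge\|q\|^2/8$.

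\smallskip\noindent\emph{Upper bound.}
Let $q=\curl n$ be the circulation of $n$ around the horizontal plaquettes. The plaquettes of a layer form a copy of $\TT$, and $q$ has sum zero on each layer. Every such $q$ is a curl, and the least value of $\|n\|^2$ given $\curl n=q$ is $(q,Gq)$.

Enlarge $\Gamma_\kappa$ to the group $\Gamma^+$ of all $(\phi,n)\in W$ for which $q$ takes values in $\Lambda_\kappa$. This group contains the subspace $W_1=\{q=0\}$. It is therefore the $Q$-orthogonal sum of $W_1$ and a discrete group, which is parametrized by $q$.

The space $W_1$ is in turn the $Q$-orthogonal sum of $W_0$ and the configurations with $\phi=0$ and $n$ constant in each direction on each layer. An admissible $\ell$ vanishes on the latter. Hence $\vv(W_1,Q)=\vv(W_0,Q)$.

On the discrete group, $Q$ equals $Q^\perp(q)=\min\{Q(\phi,n):\curl n=q\}$. Taking $\phi=0$ gives $Q^\perp(q)\le(q,Gq)$. On the other hand, since $\curl\nabla_h\phi=0$, the field $q$ is the curl of $\pm t\nu\nabla_h\phi-y$. Thus $(q,Gq)^{1/2}\le t\|\nabla\phi\|+\|y\|$, and
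\[
Q^\perp(q)\ge\frac{(q,Gq)}{1+t^2}\ge\alpha\Big[(q,Gq)+\frac{\|q\|^2}8\Big],\qquad\alpha=\frac1{2(1+t^2)} .
\]
On the $Q$-orthogonal complement of $W_1$ we have $\ell^2\le\|\ell\|^2(q,Gq)$. So there $\ell=(q,\sigma)$ for some $\sigma$ with $\|\nabla_h\sigma\|\le\|\ell\|$.

By Lemma~\ref{gin} we may replace $Q^\perp$ by its lower bound, under which the layers are independent and centered. Apply Lemma~\ref{gas} on each layer to $\sqrt\alpha\,q$, with $L=\sqrt\alpha\Lambda_\kappa$ and $c(v)=|v|^2/8$. Both sums in \eqref{hyp} are at most $\sum_{v\ne0}e^{-|v|^2/K}$, which is at most $r^{-16}$ by \eqref{Lam}. We obtain
\[
\vv(\Gamma_\kappa,Q)\le\vv(\Gamma^+,Q)\le\vv(W_0,Q)+\alpha^{-1}r^{-3}\|\ell\|^2\le\vv(W_0,Q)+\delta\|\ell\|^2 .
\]

\smallskip\noindent\emph{Lower bound.}
Shrink $\Gamma_\kappa$ to $\Gamma^-=\{(\phi,\nabla_hh):\phi\in X,\ h\in\Lambda_\kappa^T\}$, which spans $W_0$, and apply \eqref{dual} in $W_0$. The dual group consists of the functionals $(m,h)$ with $m\in(2\pi\Lambda_\kappa^*)^T$ of sum zero on each layer. Put $\vartheta=1/(4d+2\gamma)$, so that $D_\gamma\le1/\vartheta$. By \eqref{theta} and \eqref{diag},
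\begin{align*}
\mathcal C(m,m)&=(m,Gm)+\big((\Omega+J)(\nu\cdot m),\,D_\gamma^{-1}(\Omega+J)(\nu\cdot m)\big)\\
&\ge\frac12\Big[(m,Gm)+\sum_xc(m_x)\Big],\qquad
c(v)=\frac{|v|^2}8+2\vartheta(\Omega-t)^2(\nu\cdot v)^2 .
\end{align*}
Moreover $\mathcal C(\ell,m)=(m,\sigma)$, where $\sigma$ is the $h$-component of the vector of $W_0$ that represents $\ell$ with respect to $Q$. This vector has $Q$-norm at most $\|\ell\|$. Since $\|n\|\le\|y\|+(\Omega+t)\|\nabla\phi\|$, we get $\|\nabla_h\sigma\|\le(\Omega+t+1)\|\ell\|$.

We check \eqref{hyp} for $L=\sqrt2\pi\Lambda_\kappa^*$, with $\Omega$ in place of $r$. The lattice $L$ is a dilate of $\Lambda^*$ by a factor at least one, so it suffices to sum over $p\in\Lambda^*\setminus0$. If $|p|\le\Omega^{1/(2N)}$, then \eqref{dio} gives $(\nu\cdot p)^2\ge c_\nu^2/\Omega$. Otherwise $|p|^2\ge\Omega^{1/N}$. In both cases
\[
c(p)\ge\tfrac1{16}|p|^2+c'\Omega^{1/N},
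\]
with $c'>0$ independent of $p$ and of large $\Omega$. Hence the first sum in \eqref{hyp} decays faster than any power of $\Omega$. The second sum is $o(\Omega^{-16})$ by dominated convergence, because $|p|^2/K\ge32$.

Lemma~\ref{gin}, and Lemma~\ref{gas} applied to $m/\sqrt2$ on each layer, now give
\[
\vv(\Gamma_\kappa,Q)\ge\vv(\Gamma^-,Q)\ge\vv(W_0,Q)-2\Omega^{-3}(\Omega+t+1)^2\|\ell\|^2 .
\]
The last coefficient is at most $\delta$ for large $\Omega$.
\end{proof}

Fix such an $\Omega$. We now pass to the measure \eqref{joint}. For use in Section~5 we allow a small perturbation. Given a quadratic form $B$ on $W$ with $|B|\le\delta Q$, let $\la\cdot\ra_B$ be the expectation for the weight \eqref{joint} multiplied by $e^{B/2}$.

\begin{prop}\label{tilted}
If $A$ is large enough, then for all $M$, all such $B$ and all admissible $\ell$,
\[
|\la\ell^2\ra_B-\vv(W_0,Q)|\le\eps\|\ell\|^2 .
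\]
\end{prop}

\begin{proof}
Write $\mathcal M(s,y)=e^{-(1-\delta)(s^2+|y|^2)/2}P(s,y)$. Then
\[
P(s,y)=Ae^{-\delta s^2-\delta|y|^2/2}+C\,e^{-\delta s^2/2}\int_Ue^{-\delta|y|^2/4+(1-\delta/2)(y\cdot z-|z|^2/2)}\,dz .
\]
In the dual variables $(p,\xi)$, the Fourier transform of the first term is a positive constant times $A\exp(-p^2/(4\delta)-|\xi|^2/(2\delta))$. The transform of the second term is real, and its modulus is at most $C'\exp(-p^2/(2\delta)-|\xi|^2/\delta)$ with $C'$ independent of $A$. So $P$ is positive definite for large $A$. Then \eqref{joint} is $e^{-(1-\delta)Q/2}$ times a positive definite function on $\Gamma$. Lemma~\ref{gin} gives
\[
\la\ell^2\ra_B\le\vv(\Gamma,(1-\delta)Q-B)\le\vv(\Gamma,(1-2\delta)Q).
\]

Next, a Gaussian is a positive mixture of translates of any narrower Gaussian. So $\mathcal M$ is a positive mixture of translates of $e^{-(1+\delta)(s^2+|y|^2)/2}$, and $e^{-s^2/2}$ is a positive mixture of translates of $e^{-(1+\delta)s^2/2}$. Condition on the translations on all edges. The conditional weight on $\Gamma$ is a translate of $e^{-((1+\delta)Q-B)/2}$. Lemma~\ref{gin} gives
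\[
\la\ell^2\ra_B\ge\vv(\Gamma,(1+\delta)Q-B)\ge\vv(\Gamma,(1+2\delta)Q).
\]
Now apply Proposition~\ref{theta-model}. Since $\vv(W_0,Q)\le\|\ell\|^2$ and $\delta\le\frac18$, the total error is at most $4\delta\|\ell\|^2$.
\end{proof}

For $B=0$ and $b=0$, Proposition~\ref{tilted} and \eqref{diag} give \eqref{cov}.

To prove \eqref{dom}, put $g^i=0$ for $i\ge3$. Each $e^{-g^i}$ is positive definite, because $\Theta$ has positive Fourier coefficients. Let $\EE_0$ refer to the Gaussian weight $e^{-\|\nabla\phi\|^2/2}$ on $X$. Then
\[
\Phi(a)=\EE_0\prod_{e=(x,i)}e^{-g^i(\nabla\phi(e)+a(e))}
\]
is a positive definite function of $a$, so $\Phi(a)\le\Phi(0)$. If $a'$ is the projection of $a$ onto the gradients, a Gaussian shift gives
\[
\la e^{(a,\nabla\phi)}\ra=e^{\|a'\|^2/2}\,\Phi(a')/\Phi(0).
\]
Similarly $e^{f_M(0)-f_M(u)}=e^{-|T||u|^2/2}\Phi(u)/\Phi(0)$, where $u$ is viewed as the edge function $(x,i)\mapsto u_i$. This proves Theorem~\ref{main}. \qed

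\subsubsection*{Proof of Lemma~\ref{gas}}

We work in the space of functions $q:\TT\to\RR^N$ with sum zero, with $\ell=(q,\sigma)$ and $Q=(q,Gq)$. We abbreviate $\vv(\Gamma)=\vv(\Gamma,Q)$. The constants $C,C_1,C_2$ are absolute, and we use freely that $r\ge K$ is large.

Distances and the balls $B(x,s)$ are taken in the maximum norm. For a ball $B$, let $\mathcal N(B)$ be the space of functions $q$ with sum zero supported in $B$. For $\mathcal A\subset\TT$, let $\mathcal L(\mathcal A)$ be the group of $L$-valued functions with sum zero supported in $\mathcal A$. A group $\mathcal L(\mathcal A)+\sum_B\mathcal N(B)$ is closed, because it is described by conditions on the total charge of each cluster of overlapping balls. Put
\[
r_0=r,\qquad r_{j+1}=r_j^{3/2},\qquad\rho_j=17r_j,
\]
and let $n\ge0$ be the first index with $10r_{n+1}>M$.

The plan is to remove the lattice charges scale by scale. What is left in the end is a Gaussian measure on a sparse random family of balls.

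\smallskip\noindent\emph{(i) Flattening.}
Let $j\le n$. Suppose that for each $k<j$ we are given a set $X_k$ whose points have mutual distances greater than $2r_{k+1}$. To each function $F$ on $\TT$ we associate a function $F^\flat$ with the following properties.
\begin{enumerate}
\item[(F1)] $F^\flat$ is constant on $B(x,\rho_k)$ for all $x\in X_k$ and $k<j$. Each value $F^\flat(y)$ lies in the convex hull of $F(B(y,\rho_j))$.
\item[(F2)] If $k$ is the largest index with $\dist(y,X_k)\le5\rho_k$, then
\[
|\nabla F^\flat(y)|\le C_1^{k+1}\max_{B(y,8\rho_k)}|\nabla F| .
\]
If there is no such index, then $\nabla F^\flat(y)=\nabla F(y)$.
\end{enumerate}
For $x\in X_k$ choose a cutoff $0\le\psi_x\le1$ which equals $1$ on $B(x,2\rho_k)$, vanishes outside $B(x,3\rho_k)$, and satisfies $|\nabla\psi_x|\le C/\rho_k$. For fixed $k$ the supports are far apart. Define $F_j=F$,
\[
F_k=F_{k+1}+\sum_{x\in X_k}\psi_x\cdot\big(F_{k+1}(x)-F_{k+1}\big)\qquad(k=j-1,\dots,0),
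\]
and $F^\flat=F_0$.

The value $F_k(y)$ is a convex combination of values of $F_{k+1}$ on $B(y,3\rho_k)$, and $F_k$ is constant on $B(x,2\rho_k)$ for $x\in X_k$. Since $\sum_{i<k}7\rho_i\le\rho_k$, this gives (F1).

Next, $|\nabla F_k(y)|\le C_1\max_{B(y,7\rho_k)}|\nabla F_{k+1}|$, and the two gradients agree at $y$ if $\dist(y,X_k)>3\rho_k+1$. If $k$ is as in (F2), the steps with index greater than $k$ therefore do not change the gradient on $B(y,8\rho_k)$. Iterating the bound over the remaining steps gives (F2).

\smallskip\noindent\emph{(ii) The first step.}
Apply Lemma~\ref{release} with $\varpi(q)=q_x$ at each site $x$ in turn. By \eqref{hyp} we have $z(1+z)\le r^{-8}$. So the second moment is at most its average over two options: with probability $1-r^{-8}$ we impose $q_x=0$, and otherwise we halve the term $c(q_x)$. At the end we drop all the terms $c(q_x)$, by Lemma~\ref{gin}. This gives
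\begin{equation}\label{first}
\EE(q,\sigma)^2\le\EE\,\vv(\mathcal L(\mathcal A_0)),
\end{equation}
where $\mathcal A_0$ contains each site independently with probability $r^{-8}$.

\smallskip\noindent\emph{(iii) Removing islands.}
For $j<n$ and $x\in\TT$ let $\xi_j(x)\in\{0,1\}$ be independent coins, independent of $\mathcal A_0$, which equal $1$ with probability $p_j=r_j^{-15}$. We define sets $\mathcal A_0\supset\mathcal A_1\supset\dots\supset\mathcal A_n$.

An \emph{island} of $\mathcal A_j$ is a nonempty set $I\subset\mathcal A_j$ with diameter at most $16r_j$ and $\dist(I,\mathcal A_j\setminus I)>2r_{j+1}$. Distinct islands are disjoint. Choose a point $x_I$ in each island by a fixed rule. We obtain $\mathcal A_{j+1}$ from $\mathcal A_j$ by deleting all islands with $\xi_j(x_I)=0$. Let $X_j$ be the set of the points $x_I$ of the deleted islands. Put
\[
\Gamma_j=\mathcal L(\mathcal A_j)+\sum_{x\in\mathcal A_j}\mathcal N(B(x,r_j))+\sum_{k<j}\sum_{x\in X_k}\mathcal N(B(x,\rho_k)).
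\]
We claim that
\begin{equation}\label{step}
\vv(\Gamma_j)\le\EE_{\xi_j}\vv(\Gamma_{j+1})\qquad(j<n).
\end{equation}

First enlarge $\Gamma_j$ by adding $\mathcal N(B(x_I,\rho_j))$ for every island $I$. This ball contains $B(x,r_j)$ for all $x\in I$. Then treat the islands one at a time. Let $\Gamma$ be the current group and $I$ the current island. Let $\Gamma^0$ be the group obtained by deleting $I$ from the set of lattice charges while keeping all balls. Let $\Gamma^+=\Gamma+\mathcal N(B(x_I,r_{j+1}))$. We will show that
\begin{equation}\label{one}
\vv(\Gamma)\le(1-p_j)\,\vv(\Gamma^0)+p_j\,\vv(\Gamma^+).
\end{equation}
We then continue with $\Gamma^0$ if $\xi_j(x_I)=0$, and with $\Gamma^+$ otherwise. After the last island the group is contained in $\Gamma_{j+1}$. So \eqref{one} implies \eqref{step}.

Let $s=\dist(y,x_I)$. Let $F(y)$ be $1$ for $s\le2\rho_j$, be $0$ for $s\ge r_{j+1}/2$, and be affine in $\log s$ in between. Then $|\nabla F|\le C/(s\log r_j)$. Put $f=F^\flat$. By (F1), $f=1$ on $B(x_I,\rho_j)$, and both $f$ and $\Delta f$ are supported in $B(x_I,r_{j+1})$.

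To estimate $\|\nabla f\|$, consider an annulus $S\le s<2S$ with $S\ge r_j$. For $k<j$, the fraction of its sites within distance $5\rho_k$ of $X_k$ is at most $C(r_k/r_{k+1})^2=C/r_k$. The support of $\nabla f$ is covered by at most $C\log r_j$ such annuli. Hence (F2) gives
\begin{equation}\label{energy}
\|\nabla f\|^2\le\frac C{\log r_j}\Big(1+\sum_k\frac{C_1^{2k+2}}{r_k}\Big)\le\frac{C_2}{\log r_j}.
\end{equation}
We require $K\ge4C_2$.

The function $f$ is constant on every ball occurring in $\Gamma$. For the balls around $X_k$, $k<j$, this is (F1). On the balls around points of $I$ it equals $1$. On the balls around points of $\mathcal A_j\setminus I$ it equals $0$, since these have radius at most $r_{j+1}$. Therefore $\varpi(q)=\sum_xf(x)q_x$ is the total lattice charge on $I$. It maps $\Gamma$ into $L$, and its kernel in $\Gamma$ is $\Gamma^0$.

Put $c_f(v)=|v|^2/\|\nabla f\|^2$. By Cauchy--Schwarz, $c_f\circ\varpi\le Q$. By \eqref{energy} and \eqref{hyp},
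\[
\sum_{v\ne0}e^{-c_f(v)/4}\le\sum_{v\ne0}r_j^{-|v|^2/K}\le\Big(\sum_{v\ne0}r^{-|v|^2/K}\Big)^{(3/2)^j}\le r_j^{-16}.
\]
With $\tilde Q=Q-\frac12c_f\circ\varpi$, Lemmas~\ref{release} and~\ref{gin} give
\begin{equation}\label{almost}
\vv(\Gamma)-\vv(\Gamma^0)\le2r_j^{-16}\big[\vv(\Gamma^+,\tilde Q)-\vv(\Gamma^0)\big].
\end{equation}

The group $\Gamma^+$ contains the subspace $W_f=\{v\,\Delta f:v\in\RR^N\}$, whose $Q$-orthogonal complement is $\ker\varpi$. Thus $\Gamma^+=W_f\oplus\Gamma'$ with $\Gamma'=\Gamma^+\cap\ker\varpi\supset\Gamma^0$. This sum is also $\tilde Q$-orthogonal, with $\tilde Q=Q/2$ on $W_f$ and $\tilde Q=Q$ on $\Gamma'$. Consequently
\[
\vv(\Gamma^+,\tilde Q)-\vv(\Gamma^0)=2\vv(W_f)+\vv(\Gamma')-\vv(\Gamma^0)\le2\big[\vv(\Gamma^+)-\vv(\Gamma^0)\big].
\]
Since $4r_j^{-16}\le p_j$, this and \eqref{almost} prove \eqref{one}.

\smallskip\noindent\emph{(iv) The sets $\mathcal A_j$ are sparse.}
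Suppose that $x\in\mathcal A_j$ lies in no island. Then $\mathcal A_j\cap B(x,8r_j)$ is not an island, so there is $y\in\mathcal A_j$ with $8r_j<\dist(x,y)\le3r_{j+1}$.

Define $\hat{\mathcal A}_0=\mathcal A_0$, and let $x\in\hat{\mathcal A}_{j+1}$ if at least one of the following holds:
\begin{itemize}
\item $\xi_j(y)=1$ for some $y\in B(x,16r_j)$;
\item $x\in\hat{\mathcal A}_j$, and there is $y\in\hat{\mathcal A}_j$ with $8r_j<\dist(x,y)\le3r_{j+1}$.
\end{itemize}
By induction $\mathcal A_j\subset\hat{\mathcal A}_j$, and the event $\{x\in\hat{\mathcal A}_j\}$ depends only on the random variables in $B(x,4r_j)$. The two events in the second alternative are therefore independent. So $\bar p_j=\mathbb P(x\in\hat{\mathcal A}_j)$ satisfies
\[
\bar p_{j+1}\le(33r_j)^2r_j^{-15}+49r_j^3\,\bar p_j^2 .
\]
Since $\bar p_0=r^{-8}$ and $r_{j+1}^{-8}=r_j^{-12}$, induction gives $\bar p_j\le r_j^{-8}$.

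\smallskip\noindent\emph{(v) Conclusion.}
By \eqref{first} and \eqref{step}, $\EE(q,\sigma)^2\le\EE\,\vv(\Gamma_n)$. Comparison with the whole space always gives $\vv(\Gamma_n)\le\|\nabla\sigma\|^2$. Also
\[
\mathbb P(\mathcal A_n\ne\emptyset)\le M^2r_n^{-8}\le100\,r^{-5}.
\]
If $\mathcal A_n=\emptyset$, then $\Gamma_n$ is the sum of the spaces $\mathcal N(B(x,\rho_k))$ over $x\in X_k$, $k<n$. On this space $(q,\sigma)=(q,\sigma-\sigma^\flat)$ by (F1). Hence $\vv(\Gamma_n)\le\|\nabla(\sigma-\sigma^\flat)\|^2$.

Since $X_k\subset\mathcal A_k$, a given site lies within $5\rho_k$ of $X_k$ with probability at most $Cr_k^2r_k^{-8}$. Bounding the square of the maximum in (F2) by a sum of squares, we get
\[
\EE\|\nabla(\sigma-\sigma^\flat)\|^2\le C\sum_kC_1^{2k+2}\,r_k^{-6}\,r_k^2\,\|\nabla\sigma\|^2\le Cr^{-4}\|\nabla\sigma\|^2 .
\]
The two contributions add up to at most $r^{-3}\|\nabla\sigma\|^2$. \qed

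\section{Proof of Theorem~\ref{inf}}

By \eqref{dom}, the laws of $\nabla\phi$ on the tori are tight. Let $\mu_*$ be a limit point. It is a translation invariant gradient Gibbs measure, and its ergodic components are gradient Gibbs measures as well \cite{FS,Sh}. The first bound in \eqref{dom} passes to $\mu_*$. In particular, the average of $\eta(\cdot,i)$ over a cube $\mathcal K$ has second moment at most $1/|\mathcal K|$. So almost every ergodic component is tempered and has zero tilt. This proves existence.

Now let $\mu$ be any tempered ergodic gradient Gibbs measure of zero tilt. We transfer bounds from $\mu_*$ to $\mu$ by the entropy argument behind the variational principle (compare \cite{Sh}). Write $\tau_x$ for the translations.

\begin{lemma}\label{transfer}
Let $\Psi$ be a function of finitely many $\eta(e)$ such that
\[
|\Psi(\eta+\eta')-\Psi(\eta)|\le C(1+|\eta|+|\eta'|)\,|\eta'|,
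\]
where the norms are taken over these edges. Suppose that
\[
\mu_*\Big(\exp\sum_{x\in\mathcal K}\Psi\circ\tau_x\Big)\le e^{c_0|\mathcal K|}
\]
along a sequence of cubes with $|\mathcal K|\to\infty$. Then $\mu(\Psi)\le c_0$.
\end{lemma}

\begin{proof}
Put $\Sigma=\sum_{x\in\mathcal K}\Psi\circ\tau_x$. Enlarge $\mathcal K$ by a fixed margin to a cube $\mathcal K'$ containing all edges on which $\Sigma$ depends. Below, norms and the Hamiltonian $H$ are taken over the edges that meet $\mathcal K'$. Sample $\eta=\nabla\phi$ from $\mu$ and, independently, $\eta_*=\nabla\phi_*$ from $\mu_*$. Let $\zeta$ equal $\phi_*-\phi$ outside $\mathcal K'$ and be harmonic in $\mathcal K'$.

We first show that $\EE\|\nabla\zeta\|^2=o(|\mathcal K|)$. For $\lambda>0$ consider the stationary square integrable field $\xi=(\lambda-\Delta)^{-1}\nabla^*\eta$. Then $\eta-\nabla\xi=\lambda(\lambda-\Delta)^{-1}\eta$. This tends to $0$ in $L^2$ as $\lambda\to0$, because the ergodic averages of $\eta$ vanish. The function $\phi-\xi1_{\mathcal K'}$ agrees with $\phi$ outside $\mathcal K'$. Its mean Dirichlet energy is at most $|\mathcal K'|\,\EE|\eta-\nabla\xi|^2$ plus a surface term. The same holds for $\phi_*$. Harmonic extension is linear and minimizes the energy, so the claim follows.

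Let $m$ and $m_*$ be the finite-volume Gibbs distributions in $\mathcal K'$ with boundary conditions $\phi$ and $\phi_*$. Let $\tilde m$ be the image of $m$ under addition of $\zeta$. The two relative entropies between $\tilde m$ and $m_*$ add up to
\[
m\big(H(\cdot+\zeta)-H\big)+m_*\big(H(\cdot-\zeta)-H\big).
\]
We have $|V^i(s+s')-V^i(s)|\le C(|s|+|s'|)|s'|$. By the DLR equations, temperedness and Cauchy--Schwarz, the mean of the displayed quantity is therefore $o(|\mathcal K|)$. In the same way,
\[
\EE\,\tilde m(\Sigma)=|\mathcal K|\,\mu(\Psi)+o(|\mathcal K|).
\]
Finally, the entropy inequality and Jensen's inequality give
\[
\EE\,\tilde m(\Sigma)\le o(|\mathcal K|)+\EE\log m_*(e^\Sigma)\le o(|\mathcal K|)+\log\mu_*(e^\Sigma).\qedhere
\]
\end{proof}

\noindent\emph{Second moments.}
Let $\ell=(a,\nabla\phi)+(b,y)$ be admissible, with $a$ and $b$ finitely supported on $\ZZ^d$. We view $\ell$ on large tori. By \eqref{diag}, $\vv(W_0,Q)$ is a Riemann sum of a bounded, almost everywhere continuous function. So it converges as $M\to\infty$, say to $\vv_\infty(\ell)$.

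Under \eqref{joint} the variables $y_e$ are independent given $\nabla\phi$. Their conditional means and covariances are smooth functions of $\nabla\phi(e)$, bounded and with bounded derivatives. This is seen by multiplying \eqref{lift} by $e^{s^2/2}$, after which the normalizing sum is at least $1$. Hence $\Psi=\la\ell^2\mid\nabla\phi\ra$ is a local function of the gradients which does not depend on $M$ and has the regularity required in Lemma~\ref{transfer}.

Choose $\lambda>0$ with $\lambda(\|a\|_1+\|b\|_1)^2\le\delta$. For $0\le\lambda'\le\lambda$ and large $M$, the forms
\[
B=\pm\lambda'\sum_{x\in\mathcal K}(\ell\circ\tau_x)^2
\]
satisfy $|B|\le\delta Q$. The derivative of $\log\la e^{B/2}\ra$ in $\lambda'$ is $\pm\frac12\sum_{x\in\mathcal K}\la(\ell\circ\tau_x)^2\ra_B$. We bound it by Proposition~\ref{tilted} and integrate over $\lambda'$. We then apply Jensen's inequality conditionally on $\nabla\phi$ and let $M\to\infty$. This yields
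\[
\log\mu_*\Big(\exp\Big(\pm\frac\lambda2\sum_{x\in\mathcal K}\Psi\circ\tau_x\Big)\Big)
\le\frac\lambda2|\mathcal K|\big(\pm\vv_\infty(\ell)+\eps\|\ell\|^2\big).
\]
By Lemma~\ref{transfer},
\begin{equation}\label{infcov}
|\mu(\Psi)-\vv_\infty(\ell)|\le\eps\|\ell\|^2 .
\end{equation}
The case $b=0$ is (a).

\smallskip\noindent\emph{Proof of (b).}
We need uniform integrability. Let $Y=(a,\eta)$, where $\|a\|=1$ and $a$ is supported on edges $(x,i)$ with $x$ in a cube of side $R$. The translates of $a$ by the points of one coset of $R\ZZ^d$ are orthonormal. For a finite subset $\mathcal I$ of such a coset, integrating \eqref{dom} against a Gaussian gives
\[
\mu_*\Big(\exp\frac14\sum_{x\in\mathcal I}Y^2\circ\tau_x\Big)\le2^{|\mathcal I|/2}.
\]
For $s>0$ put $\Psi=\frac14(Y^2-s)_+$, so that $e^\Psi\le1+e^{(Y^2-s)/4}$. Expanding the product gives
\[
\mu_*\Big(\exp\sum_{x\in\mathcal I}\Psi\circ\tau_x\Big)\le\big(1+\sqrt2e^{-s/4}\big)^{|\mathcal I|}.
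\]
Take cubes whose side is a multiple of $R$. By H\"older's inequality over the $R^d$ cosets, Lemma~\ref{transfer} applies to $R^{-d}\Psi$ with $c_0=R^{-d}\sqrt2e^{-s/4}$. Hence
\[
\mu\big((Y^2-s)_+\big)\le6e^{-s/4},
\]
uniformly in $a$. For each $f$ the variables $Y_R(f)^2$, $R\ge1$, are therefore uniformly integrable.

Suppose that $\mu$ scales to a free field with matrix $\mathsf A$ along $R_n$. Then the second moments converge. Since $R^2D_\gamma(k/R)\to D_\gamma^0(k)$, part (a) gives
\[
\Big|\int|k\cdot\hat f(k)|^2\Big(\frac1{(k,\mathsf Ak)}-\frac1{D^0_\gamma(k)}\Big)dk\Big|\le\eps\int|\hat f(k)|^2dk .
\]
This extends to all $f\in L^2$. Take $\hat f(k)$ parallel to $k$ and concentrated near a pair of opposite points. It follows that
\[
\Big|\frac{|k|^2}{(k,\mathsf Ak)}-\frac{|k|^2}{D^0_\gamma(k)}\Big|\le\eps\qquad(k\ne0).
\]
For $k=e_1$ and $k=e_2$ this gives $\mathsf A_{11},\mathsf A_{22}\le(1-\eps)^{-1}$. For $k=e_1\pm e_2$ it gives $(k,\mathsf Ak)\ge2\big(\frac4{4+\gamma}+\eps\big)^{-1}$. The last two values of $(k,\mathsf Ak)$ add up to $2(\mathsf A_{11}+\mathsf A_{22})$. Hence $1-\eps\le\frac4{4+\gamma}+\eps$, contrary to $2\eps<\gamma/(4+\gamma)$.

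\smallskip\noindent\emph{Proof of (c).}
Fix a unit vector $\nu'\perp\nu$. For an edge $e$ in direction $1$, let $w(s)$ and $w_2(s)$ be the conditional mean and variance of $\nu'\cdot y_e$ given $\nabla\phi(e)=s$. Let $b:\ZZ^2\times\{0\}\to\RR$ have finite support and sum zero, and put $\ell=\sum_xb(x)\,\nu'\cdot y_{(x,1)}$. On $W_0$ we have $\nu'\cdot y=\nabla_h(\nu'\cdot\theta)$. So by \eqref{diag}
\[
\vv_\infty(\ell)=\int_{[-\pi,\pi]^2}|\hat b(k)|^2\frac{\lambda_1}{\lambda_1+\lambda_2}\frac{dk}{(2\pi)^2}.
\]
The corresponding function $\Psi$ is
\[
\Psi=\Big(\sum_xb(x)\,w(\eta(x,1))\Big)^2+\sum_xb(x)^2\,w_2(\eta(x,1)).
\]
Suppose that the series in (c) converges. Then $\mu(\Psi)=\int|\hat b|^2\varrho\,dk/(2\pi)^2$ for a continuous function $\varrho$ which does not depend on $b$. The functions $b$ considered are dense in $\ell^2(\ZZ^2)$. So \eqref{infcov} gives
\[
\Big|\varrho(k)-\frac{\lambda_1(k)}{\lambda_1(k)+\lambda_2(k)}\Big|\le\eps\qquad(k\ne0).
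\]
Letting $k\to0$ along the two axes, we get $\varrho(0)\ge1-\eps$ and $\varrho(0)\le\eps$. This is impossible, because $\eps<\frac12$. \qed

\subsection*{Examples}
\begin{enumerate}
\item[(a)] Take $d=3$, $\gamma=12$ and $\eps=\frac18$. The normalized spectral density $|k|^2/D^0_\gamma(k)$ equals $1$ on the three axes and $\frac14$ on the diagonals $e_1\pm e_2$. For every scaling limit the corresponding values are at least $\frac78$ and at most $\frac38$. By \eqref{dom} the variance of $\phi(x)-\phi(0)$ is bounded uniformly in $x$ and $M$. So this interface is localized, yet it does not scale to a free field. By Theorem~\ref{inf}(c), its covariances are not $O(|x|^{-2-\alpha})$ for any $\alpha>0$.

\item[(b)] If one does not ask for convexity at infinity, one can take the simpler potentials $V^i(s)=\frac12s^2-\log\Theta(\omega_is\nu)$ for $i=1,2$. Then $\mathcal M(s,y)=e^{-(s^2+|y|^2)/2}$, and $\Theta$ is bounded away from zero. The proofs of \eqref{cov}, \eqref{dom} and Theorem~\ref{inf} apply as they stand. Here $V^1$ and $V^2$ contain the same bounded quasi-periodic function, at two frequencies whose ratio is as close to $1$ as we wish.
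\end{enumerate}

\end{document}
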